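\documentclass[11pt,oneside,a4paper]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{maintheorem}{Theorem A}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{roadmap}{Roadmap}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cL}{\mathcal L}
\newcommand{\rebr}{\operatorname{rebr}}
\newcommand{\imbr}{\operatorname{imbr}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Real morsifications are unique up to triangle moves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Any two real morsifications of a reduced real plane curve singularity have divides related by triangle moves, and these divides are malleable. This answers a question of A'Campo and proves the malleability conjecture of Fomin--Pylyavskyy--Shustin--Thurston. No assumption is made on the branches. The main ingredient is a foliation of the plane, built from a given morsification, that assigns a divide to every finite set invariant under two reflections. Moving the finite set produces the triangle moves.
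\end{abstract}

\maketitle

\section{Introduction}

\subsection*{The uniqueness problem}

Let $(C,0)$ be a reduced real plane curve germ with $\rebr(C,0)$ real branches and $\imbr(C,0)$ pairs of conjugate branches. A real morsification is a real nodal deformation whose fibers over small positive parameters have $\delta(C,0)-\imbr(C,0)$ hyperbolic nodes and are otherwise smooth \cite{LS,Po}. The real locus of such a fiber is its divide.

The divide is not determined by the germ. A \emph{triangle move}, which pushes an arc across a double point, can turn one divide of $(C,0)$ into another. We prove that this is the only ambiguity.

\begin{maintheorem}
Let $(C,0)$ be a reduced real plane curve germ of multiplicity $m$. The divides of any two real morsifications of $(C,0)$ are related by isotopies and triangle moves. Their common class contains a scannable divide on $m$ strands. In particular, every algebraic divide is malleable.
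\end{maintheorem}

The scannable divide is read from the Puiseux expansions in Section~\ref{sec:proof}. The theorem is topological: we do not claim that the intermediate divides come from deformations of $(C,0)$.

\subsection*{Historical account}

A'Campo \cite{AC75} and Gusein-Zade \cite{GZ} constructed real morsifications when all branches are real. Leviant and Shustin \cite{LS} treated many germs with nonreal branches, and Portilla Cuadrado \cite{Po} proved existence in general.

The problem of classifying the divides of a real singularity, up to isotopies with transverse triple points, was raised by A'Campo \cite[\S2]{AC99} and taken up in \cite{FPST}. Trigonal morsifications were studied in \cite{JP}. Fomin, Pylyavskyy, Shustin and Thurston call a divide \emph{malleable} if triangle moves make it scannable, so that the method of Couture and Perron \cite{CP} gives it a positive braid. They conjectured that all algebraic divides are malleable \cite[Conjecture 14.10]{FPST}.

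Malleability is a hypothesis in several results on their conjecture relating singularities to quiver mutation. For instance, Casals \cite{Ca} proved that the mutation class of the quiver of a malleable algebraic divide determines the integral monodromy module, and hence the topological type of an irreducible germ. By Theorem~A, his result applies to every real morsification.

\subsection*{Scannings and a sketch of the proof}

Project the deformed curve to a generic real coordinate $x$. We show that some fiber consists of $m$ real points. This fiber cuts the divide into a left and a right tangle. Transport its foliation by vertical lines to the fiber over $x=-r$. There we have two reflections, coming from complex conjugation over $-r$ and over $r$.

The existence of the left tangle turns out to be equivalent to two inequalities between the foliation and its image under the first reflection, and the tangle can be recovered from the foliation. These inequalities do not mention the points of the curve. The same holds on the right.

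The central step is to satisfy the left and right inequalities with one foliation, for the reflections given by the Puiseux expansions. We can then move the points freely among sets invariant under both reflections. An induction on the multiplicity brings them to a standard position.

\subsection*{Organization of the paper}

Section~\ref{sec:conv} fixes the conventions. Section~\ref{sec:one} treats one reflection, and Section~\ref{sec:two} treats two. The induction is in Section~\ref{sec:ind}. Theorem~A is proved in Section~\ref{sec:proof}, and Section~\ref{sec:ex} contains an example.

\section{Conventions and notation}\label{sec:conv}

Two divides, or two tangles of immersed curves, are \textbf{equivalent} if they are related by isotopies and triangle moves. A divide is \textbf{scannable} if it consists of transverse graphs over an interval, with some pairs of adjacent graphs joined by caps at the two ends.

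\subsection*{Scannings}

Fix an irrational $\epsilon\in(0,1/4)$ and put $\theta_\infty=(1+\epsilon)\pi/2$.

\begin{definition}
A \textbf{scanning} is a smooth function $\theta:\C\to\R$ equal to $\theta_\infty$ outside a compact set. Its \textbf{leaves} are the integral curves of $e^{i\theta}$.
\end{definition}

By the Poincar\'e--Bendixson theorem, some orientation preserving diffeomorphism $\Phi$ of the plane takes the leaves to upward vertical lines \cite{Sm}.

Angles are always real numbers. An isotopy acts on them by continuity. Conjugation acts by $\alpha\mapsto\pi-\alpha$, so that
\[
\overline\theta(z)=\pi-\theta(\overline z).
\]
A \textbf{graded curve} is an embedded curve with a continuous tangent angle, as in \cite{KS}. Leaves are graded by $\theta$. A crossing of two graded curves has \textbf{degree} $d$ if the difference of their angles lies in $(d\pi,(d+1)\pi)$. It is \textbf{positive} if $d\ge0$. Degrees are preserved by ambient isotopies.

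A graded arc has a \textbf{chord angle}: the argument of its chord, determined by continuity as the arc shrinks to a point. The \textbf{lead} of $\theta$ over a graded arc $\gamma$ is $\pi/2$ minus the chord angle of $\Phi(\gamma)$, where $\Phi$ sends the angle $\theta$ to $\pi/2$. It depends on $\gamma$ only through its ends and its chord angle. It lies in $\pi\Z$ exactly when the ends are on one leaf. We only use its location relative to $\pi\Z$, which is independent of $\Phi$.

\begin{lemma}\label{lem:comp}
\begin{enumerate}
\item If a leaf $f$ contains an end of $\gamma$ or separates its ends, the sign of the lead depends only on the graded curve $f$.
\item A positive lead remains positive when $\theta$ increases. A strict increase makes a zero lead positive.
\item If $\theta$ is greater (smaller) than the angle of $\gamma$ along $\gamma$, the lead is positive (negative).
\item Suppose that a graded chord $\lambda$ of a disk separates the ends of a graded arc $\gamma$ in the disk, and that the angle of $\gamma$ exceeds that of $\lambda$ by more than $d\pi$ at all common points. Then an arc with the ends and chord angle of $\gamma$ that crosses $\lambda$ once does so with degree at least $d$.
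\end{enumerate}
\end{lemma}

\begin{proof}
For (1), join two scannings that contain $f$ by a segment. Along it, the ends of $\gamma$ are always on one leaf or never are. For (2), the transverse displacement of a leaf is the integral of the variation of $\theta$ against a positive weight. For (3), apply (2) to $\theta$ and a comparable scanning tangent to $\gamma$. For (4), straighten $\lambda$ and add $d\pi$ to its grading. Choose a scanning that contains $\lambda$ and is smaller than the angle of $\gamma$ along $\gamma$, and apply (3).
\end{proof}

Let $Z\subset\C$ be finite. A \textbf{position} of $Z$ is a path component of the space of scannings for which the points of $Z$ lie on distinct leaves. We write $v\le v'$ if $v,v'$ have representatives $\theta\le\theta'$.

Along a generic increasing path the position changes by \textbf{exchanges}: two consecutive points pass each other, turning clockwise in the coordinate $\Phi$. The new position depends only on the old one and on the pair. Starting from any representative, an exchange is realized by raising it near a transversal arc joining the two points.

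We freely take maxima and minima of scannings. Apart from tangency to prescribed leaves, all conditions imposed on them are open, so the results can be smoothed.

\subsection*{Real motions}

A \textbf{real motion} is a path of conjugation invariant configurations in $\C$, with parameter $x$, that ends at a configuration of real points. We allow finitely many collisions, of the forms $y^2=(x-c)^2$ and $y^2=x-c$. The real points trace a tangle.

Resolve each collision by letting the two points turn clockwise, as they do when $x$ passes above $c$ in the complex plane. Extend the resulting braid to a compactly supported isotopy and pull back the constant scanning. This defines the \textbf{position of the real motion}, which is a position of the initial configuration.

\section{The case of one reflection}\label{sec:one}

In this section $Z$ is invariant under conjugation. For a scanning $\theta$ put
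\[
\Theta=\theta-\overline\theta .
\]
For $\Im z>0$, let $A(z)=A(\overline z)$ be the lead of $\theta$ over the segment from $\overline z$ to $z$, graded by $\pi/2$. The function $A$ extends continuously to $\R$, where it has the sign of $\Theta$.

\begin{definition}
A set $\cL$ of leaves is \textbf{ahead} if
\begin{enumerate}
\item[(A1)] $\Theta>-\pi$ on $\cL\cap\overline\cL$, and
\item[(A2)] whenever $z$ and $\overline z$ lie on the same leaf of $\cL$, we have $\Theta(z)>0$ or $A(z)>0$.
\end{enumerate}
A scanning is ahead if the set of all its leaves is. A position is \textbf{realizable} if it has a representative that is ahead.
\end{definition}

Both conditions are open and are preserved by isotopies that commute with conjugation. Neither involves $Z$.

\subsection*{Arcs between conjugate points}

Let $B:\C\to\R$ be compactly supported, with $B(\overline z)=-B(z)$. Pairs of conjugate integral curves of $e^{iB}$ bound an increasing family of strips $R_t$, $t>0$, around $\R$. We call $B$ a \textbf{floor} for $\cL$ if $B<\theta$ on $\cL$. By (A1) and a partition of unity, the floors of a finite set of leaves that is ahead form a nonempty convex set.

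\begin{lemma}\label{lem:arc}
Let $\cL$ be finite and ahead, with floor $B$. Let $z\notin\cL\cup\overline\cL$ lie on the upper boundary of $R_t$. Then there is a graded arc $\gamma\subset R_t$ from $\overline z$ to $z$, transverse to $\partial R_t$ and of chord angle $\pi/2$, whose angle is smaller than $\theta$ at every point of $\gamma\cap\cL$.
\end{lemma}

\begin{proof}
Use equivariant coordinates in which $B=0$. Then $\theta>0$ on $\cL$. After narrowing the strip slightly, $\cL$ meets it in disjoint chords transverse to the boundary. Choose $\gamma$ to meet only the chords that separate $\overline z$ from $z$, once each. To compare angles with one such chord $g$, we may isotope $\gamma$ to a vertical segment and $g$ to a segment or a semicircle.

If both ends of $g$ are on the same side, its angles there lie in consecutive intervals $(j\pi,(j+1)\pi)$ and $((j+1)\pi,(j+2)\pi)$ with $j\ge0$. The semicircle then crosses $\gamma$ with angle greater than $\pi/2$. Otherwise both angles lie in one interval $(j\pi,(j+1)\pi)$. The conclusion again holds, unless $j=0$ and $g$ runs from a point $a$ on the left of $\overline z$ to a point on the right of $z$.

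Suppose that this happens. Move $w$ along $g$ from $a$ until it first meets $\overline g$, which occurs at the latest on $\R$. The arcs $g$, $\overline g$ and the lower boundary enclose a triangle, and $g$ reaches $\overline g$ from the left. Hence $\Theta(w)\in[-\pi,0]$.

Now take a scanning of the strip that contains $g$ and is transverse to the boundary. For it $A(a)<0$, because $\overline a$ is on the left of $g$. Along our path, $A$ cannot vanish before $\overline w$ lies on $g$. Thus $A(w)\le0$ at the final point. There $A(w)$ depends only on $g$, so (A2) fails.
\end{proof}

\begin{corollary}\label{cor:strong}
If $\cL$ is ahead, then $A>0$ on $\cL$. If $\theta$ is ahead and $\theta'\ge\theta$, then $\theta'$ is ahead.
\end{corollary}

\begin{proof}
Suppose that $A\le0$ somewhere on a leaf $f$. After perturbing $f$, which keeps it ahead, we find $z$ with $A(z)<0$ such that $f$ separates $z$ from $\overline z$. Apply Lemma~\ref{lem:arc} to $f$ and $z$. Some scanning containing $f$ exceeds the angle of $\gamma$ along all of $\gamma$. This contradicts parts (1) and (3) of Lemma~\ref{lem:comp}. The second assertion follows from part (2).
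\end{proof}

\subsection*{Sweeps}

Consider the strips $R_t$ of some $B$. Let $\theta_t$ be a continuous nondecreasing family of scannings of $R_t$, equal to $\theta_\infty$ outside a fixed compact set. Assume that $0<\theta_t-B<\pi$ on $\partial R_t$, and on all of $R_t$ for small $t$. Every leaf then crosses $R_t$ from bottom to top. Let $h_t(z)\in\R$ be the coordinate of the foot of the leaf through $z$.

\begin{definition}
The family is a \textbf{sweep} if for large $t$ it is a fixed scanning, with the points of $Z$ on distinct leaves, and if
\[
h_t(z)>h_t(\overline z)
\]
whenever $z\in Z$ lies on the upper boundary of $R_t$.
\end{definition}

Perturb a sweep so that it is generic and strictly increasing on a large compact set. Draw the graphs of $t\mapsto h_t(z)$ for $z\in Z\cap R_t$. When a conjugate pair enters the strip, join the two new graphs by a vertical segment. Rounding the corners gives the \textbf{tangle of the sweep}.

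If two points of $Z$ are on one leaf, the graph of the higher point has the greater slope, by the proof of Lemma~\ref{lem:comp}(2). Thus the graphs are transverse. An entering point is the highest or the lowest point of its leaf, so the rounded corners are also transverse to every graph through them.

\begin{lemma}\label{lem:sweep}
Let $\cL$ be a finite set of leaves that is ahead, avoids $Z$ and separates its points. There are sweeps ending at a scanning that contains $\cL$, and their tangles are equivalent. The class does not change when $\cL$ is deformed through such sets.
\end{lemma}

\begin{proof}
Choose a floor and coordinates in which it is zero. Take the arcs of Lemma~\ref{lem:arc} for the conjugate pairs of $Z$. Choose a scanning $\theta'>0$ that contains $\cL$ and exceeds the angles of these arcs along them. For $\kappa$ small and $K$ large, put
\[
\theta_t(z)=\min\bigl\{\theta'(z),\ \pi-\kappa+K(t-|\Im z|)\bigr\}.
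\]
When a pair enters, $\theta_t$ still exceeds the angle of its arc. By Lemma~\ref{lem:comp}(3), this is a sweep.

Two sweeps with the same floor are joined to their maximum by segments of sweeps. A sweep persists under small changes of $B$ and $\cL$, and the set of floors is convex. It therefore suffices to follow the tangle along a generic path of sweeps.

Triple points give triangle moves, and passing a corner is an isotopy. The only other event is that two pairs enter at the same time. Both boundary lines are transversals, so the upper ends of the two vertical segments are in the same order as the lower ends. Thus the segments are not nested. If they overlap, their crossing moves from one end of the overlap to the other, by one triangle move for each graph in between.
\end{proof}

\subsection*{Removing bigons}

\begin{lemma}\label{lem:tight}
Let $K$ be either $Z$ or an invariant union of disjoint disks around its points. Let $\cL$ be a finite set of leaves that is ahead and separates the points of $Z$; if $K=Z$, assume that it avoids $Z$. Then $\cL$ can be deformed relative to $K$, remaining ahead, until it forms no bigon with $\overline\cL$ outside $K$. Any two isotopic systems without such bigons differ by a diffeomorphism that fixes $K$ and commutes with conjugation.
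\end{lemma}

Here isotopies may slide the parallel ends of the leaves.

\begin{proof}
Make $\cL$ transverse to $\overline\cL$ and take an innermost bigon. Every point of $\cL\cap\R$ is a crossing. Hence the bigon is disjoint from its conjugate, or equal to it with two real corners, or shares one real corner $q$ with it. Push $\cL$ across the bigon, and $\overline\cL$ symmetrically. No crossing is created.

Each crossing keeps its degree and its value of $A$ in (A2) until it merges with a neighbor. The two degrees are consecutive and at least $-1$, so $\Theta\ge0$ at that moment. In the second case both crossings are positive, so $\Theta>0$. In the third case two conjugate corners $p,\overline p$ merge into $q$, which acquires the degree of $p$. Since $A(p)\ge\pi$ by Corollary~\ref{cor:strong}, we have $\Theta(q)\ge2\pi$ when they merge. Thus $\cL$ stays ahead.

If $\cL$ and $\cL'$ are isotopic and have no bigons, uniqueness of minimal position \cite[Chapters 1 and 2]{FM} gives an ambient isotopy taking $(\cL',\overline{\cL'})$ to $(\cL,\overline\cL)$. It takes conjugation to an involution that permutes the vertices, edges and regions of $\cL\cup\overline\cL$ as conjugation does. The regions are disks with at most one point of $Z$, so the two involutions are conjugate cell by cell.
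\end{proof}

\begin{theorem}\label{thm:one}
Each realizable position $v$ determines an equivalence class of tangles $T(v)$ with the following properties.
\begin{enumerate}
\item The position $v$ of a real motion is realizable, and the tangle of the motion is $T(v)$.
\item If $v$ is realizable and $v'$ is obtained by an exchange, then $v'$ is realizable, and $T(v')$ is $T(v)$ followed by the corresponding crossing.
\end{enumerate}
\end{theorem}

\begin{proof}
Take a representative that is ahead, choose a leaf between each two consecutive points, and apply Lemma~\ref{lem:sweep}. By Lemma~\ref{lem:tight}, the class depends only on $v$.

For (2), we may raise the end of the sweep above the representative while keeping the chosen leaves. Prolong the sweep by an increase that performs the exchange. Its new end is ahead by Corollary~\ref{cor:strong}.

For (1), an equivariant change of initial coordinates lets us assume that the conjugate pairs descend to $\R$ in order of height, while the higher pairs stay fixed. We construct a sweep with $B=0$ and with $\theta_t>0$ and $A>0$ throughout. Start with the constant scanning on a thin strip.

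At a crossing of two real points, perform their exchange inside the strip. This preserves both inequalities.

When a pair $s,\overline s$ descends, widen the strip past it. Extend a first integral $h$ of the scanning so that it increases along each new horizontal line and satisfies $h(z)>h(\overline z)$ for the new points with $\Im z>0$. These conditions say that $0<\theta<\pi$ and $A>0$ on the new part. They are convex, and they allow $h(s)>h(\overline s)$ to be any two values in the gap where the pair lands.

Finally, extend $h$ in the same way to a function that is linear outside a compact set. The resulting scanning is ahead. Each step changes the position and the tangle exactly as the real motion does.
\end{proof}

\begin{lemma}\label{lem:twist}
Let $\theta$ be ahead, with the points of $Z$ on distinct leaves. For $c$ in an invariant subset of $Z$, choose angles with $\alpha_c+\alpha_{\overline c}>\pi$. An isotopy that fixes $Z$ and is supported near these points takes $\theta$ to a scanning that is ahead and equals $\alpha_c$ near each $c$.
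\end{lemma}

\begin{proof}
First make $\theta$ constant near $c$. Rotate the circle of radius $\rho$ about $c$ by $(\alpha_c-\theta(c))\chi(\rho)$, where $\chi$ is a cutoff with tiny support and $|\rho\chi'|$ small. The new scanning is arbitrarily close to
\begin{equation}\label{eq:twist}
(1-\chi)\theta(c)+\chi\alpha_c .
\end{equation}
By convexity, $\Theta>-\pi$ near $c$, and $\Theta>0$ there if $c$ is real. Near a nonreal $c$, the points $z,\overline z$ lie on different leaves. Elsewhere nothing changes.
\end{proof}

\section{The case of two reflections}\label{sec:two}

A \textbf{half braid} is a pair $(Z,\psi)$. Here $\psi$ is the end of an isotopy of $\C$ that rotates clockwise by $\epsilon\pi$ near infinity, and both $Z$ and $\psi(Z)$ are invariant under conjugation. We identify pairs joined by a path of such pairs. For a scanning $\theta$, put $\theta^\dagger=\overline{\psi_*\theta}$. This is again a scanning, and $\dagger$ reverses inequalities.

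\begin{definition}
A position $v$ of $Z$ is \textbf{admissible} if $v$ and the position $v^\dagger$ of $\psi(Z)$ are realizable.
\end{definition}

\subsection*{The carousel}

Take the Puiseux roots $y_1,\dots,y_m$ of a reduced real germ transverse to the $y$-axis. Their motion along $x=re^{i\pi(1-t)}$, $0\le t\le1$, defines an \textbf{algebraic half braid}. We realize it by a version of L\^e's carousel \cite{Le}. Assume $m\ge2$.

A \textbf{cluster} $K$ is the set of roots that agree with a given root up to some exponent. If $|K|\ge2$, let $e_K\ge1$ be the first exponent at which two of its members differ. For singletons put $e_K=e_\infty$, an irrational number greater than $10$ and than all the other $e_K$. Let $y_K$ be the common part of $K$ below $e_K$. Without changing the half braid, delete from each root all terms except those of exponent $e_K$ for a cluster $K$ containing it.

Take nested round disks $D_K$ centered at $y_K(x)$, with radii of order $r^{e_K}$, and surround each by an annular \textbf{collar}. The isotopy $\psi_t$ moves the center of $D_K$ and rotates the disk clockwise by $e_K\pi t$, apart from the smaller disks and their collars. Outside the largest collar it rotates by $\epsilon\pi t$. On each collar the angular speed interpolates by a monotone function $\chi\in[0,1]$ of the radius, flat at both ends.

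Let $S$ be the compact surface obtained by removing the disks of the singletons and the exterior of the largest collar. It is a union of collars and \textbf{pieces}, each piece being a disk with at least two holes.

For $r$ small the collars can be given large moduli. Then $\psi_t$ turns every tangent direction clockwise, at a rate bounded below. Continue $\psi_t$ for all real $t$, and let $\eta_j$ be the pullback of the constant angle $\pi/2$ by $\psi_{j+1/2}$. Thus $\eta_0$ is a scanning, and
\begin{equation}\label{eq:eta}
\eta_{j+1}>\eta_j,\qquad \eta_{j+n}-\eta_j\longrightarrow\infty\quad\text{uniformly as }n\to\infty .
\end{equation}

Put $\psi=\psi_1$. Let $G$ be the infinite dihedral group generated by conjugation and by its pullback under $\psi$. Its elements are $g_j$, $j\in\Z$, where $g_j\eta_0=\eta_j$. They permute the pieces by Euclidean isometries, acting on them through a finite group. We call $g_jX$ the $j$th \textbf{copy} of an object $X$. Consecutive copies are exchanged by a reflection conjugate to one of the two generators. Degrees between copies are computed as the later angle minus the earlier one.

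\begin{theorem}\label{thm:two}
Every admissible position of an algebraic half braid has a representative $\theta$ such that both $\theta$ and $\theta^\dagger$ are ahead, for the carousel $\psi$. Moreover, leaves of $\theta$ separate the disks of the singletons, together with their collars, from each other.
\end{theorem}

\begin{roadmap}
\begin{enumerate}
\item We cut the plane into triangles by finitely many leaves.
\item We put all nearby copies of these leaves in nearly minimal position at once.
\item We compare overlapping triangles in the universal cover.
\item This comparison lets us solve a system of inequalities for $\theta$.
\item We check (A2) in each intersection of a triangle with its conjugate.
\end{enumerate}
\end{roadmap}

\subsection*{Triangles}

By Lemma~\ref{lem:twist} and a radial expansion, $v$ has a representative that is ahead and equals $\eta_0$ on the disks of the singletons. Let $\cL$ consist of its leaves $f_a$ through the points $a\in Z$, one leaf between each two consecutive disks, and a distant straight leaf on each side.

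A region between consecutive lines of $\cL$ is a \textbf{triangle}. Its sides are the two \textbf{rays} of some $f_a$ and a line $P$ avoiding $Z$, called its \textbf{base}. The isotopy class of $\cL$ relative to the disks depends only on $v$, since the grading fixes the twisting around each disk. The same construction applies to $v^\dagger$. By Lemma~\ref{lem:tight}, a system in this class is ahead, and so is its image under $\dagger$, provided that consecutive copies have no bigons.

Remove the disks of the singletons, add the circle at infinity, and identify the compactified universal cover with a round disk. A lift $X$ of a base or a ray is a graded arc in this disk. Let $\varphi(X)\in\R$ be its chord angle. If two lifts have linked ends, the degree of their straight chords is their \textbf{essential degree}. It is the degree of their crossing whenever they cross only once.

\begin{lemma}\label{lem:periodic}
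For every $J$ we can choose $\cL$ so that the following hold for the copies $i<j\le i+J$.
\begin{enumerate}
\item Two lifted arcs meet only if their ends are linked.
\item If their essential degree is $d$, their angles differ by more than $\pi\min(d,0)$ at every common point.
\item Consecutive copies have no bigons, except that some positive crossings on the fixed line of their reflection are replaced by three consecutive positive crossings.
\end{enumerate}
The bases avoid the collars of the singletons. The angle of $\cL$ equals $\eta_0$ outside $S$, and differs from $\eta_0$ by less than $N\pi$, for an integer $N$ independent of $J$.
\end{lemma}

\begin{proof}
\emph{Normal form.} Give the pieces their conformal hyperbolic metrics with geodesic boundary. Isotope each arc so that it crosses the pieces along geodesics perpendicular to the boundary, and the collars along spirals whose polar angle is affine in $\chi$. Outside $S$ the arcs are radial; the two distant lines are left alone. Arcs may now overlap.

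The \emph{slope} of a spiral is its angular displacement toward the left of a traveler on it, divided by the total twist of $\psi$ across that collar. It does not depend on the direction of travel. All collars twist in the same sense. Hence each element of $G$ acts on slopes by
\[
s\longmapsto\pm s+c,
\]
with the same sign and the same constant on all collars. The sign is negative exactly for reflections.

\smallskip\noindent\emph{Separating parallel segments.} Consider an oriented geodesic segment of an arc. Let $s_1,s_2,\dots$ be the slopes met after it and $s_{-1},s_{-2},\dots$ those met before it. When the arc ends, repeat the last slope. Define the \emph{key} of the segment to be
\[
(s_1-s_{-1},\ s_2-s_{-2},\ \dots),
\]
and order keys lexicographically. The constant $c$ cancels. Thus keys are preserved by $G$, except that they change sign under reflections. They also change sign when the segment is reversed.

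Move each segment of $\cL$ to its left by a small signed distance that is an odd increasing function of its key. Perturb these distances so that their absolute values are nonzero and distinct. Separate the common ends on the outer circle in their order of arrival, and adjust the spirals. The other copies move accordingly, and in all of them a greater key lies further left. This is a variant of the usual ordering of parallel paths by their divergence, as in \cite{CL}.

Take two lifted arcs. The lifted pieces and collars form a tree, and distinct perpendiculars to one boundary line are disjoint and end on different boundary lines. So if the arcs share no segment, they cross at most once.

Otherwise they share one maximal run of segments. Let $\delta^-$ and $\delta^+$ be the differences of their slopes just before and just after it. Their transverse order is the sign of $-\delta^-$ before the run and of $\delta^+$ after it. On a segment of the run, the difference of the keys has the sign of $-\delta^-$ if the beginning is nearer, and of $\delta^+$ if the end is nearer. At a middle segment the relevant entry is $\delta^+-\delta^-$. Therefore the order is constant if the two signs agree, and changes exactly once if they do not. One of $\delta^\pm$ can vanish only for arcs of one copy with a common end, and then the order is constant. In particular each copy is embedded.

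\smallskip\noindent\emph{Remaining overlaps.} A displaced segment can still coincide with its own copies. The elements responsible act on its piece trivially or by the reflection perpendicular to it. Two such copies have equal keys, so their order changes at this segment and their ends are linked. In the trivial case the later angle exceeds the earlier one, by \eqref{eq:eta}.

Suppose that reflections occur. The angles of the successive copies through the segment differ alternately by two multiples $\beta_1,\beta_2$ of $2\pi$, with $\beta_1+\beta_2>0$. Tilt the segment slightly about its midpoint. This increases one of $\beta_1,\beta_2$ and decreases the other. If one of them is nonpositive, choose the tilt that increases it.

Two copies of opposite parity now cross once or three times. The outer crossings of a triple have the essential degree. The middle one either has greater degree or is positive. This proves (1) and (2). For consecutive copies, the crossing in minimal position is on the fixed line and is positive by (A2). So the corresponding $\beta$ is nonnegative, and if it is zero the chosen tilt gives a single crossing. This proves (3).

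Only finitely many copies are involved, so all perturbations can be taken small enough. They do not affect the bound $N$.
\end{proof}

By (3), both $\cL$ and $\cL^\dagger$ are ahead.

\subsection*{Comparing carriers}

Fix a lift of a point $z\in S$. Its \textbf{carrier} $X_j$ in copy $j$ is the lifted arc containing it, if there is one, and otherwise the lifted triangle containing it. An arc is its own only side. For a triangle, $\varphi$ denotes the chord angle of its base.

Let $E_j\subset S$ be the set where all crossings between the sides of $X_j$ and those of $X_{j+1}$ are positive. It is closed, because carriers can only shrink in a limit.

\begin{lemma}\label{lem:carrier}
We have $\varphi(X_{j+1})>\varphi(X_j)-\pi$. On $E_j$ we have $\varphi(X_{j+1})>\varphi(X_j)$.
\end{lemma}

\begin{proof}
Put $X=X_j$ and $X'=X_{j+1}$. All their crossings have degree at least $d$, where $d=0$ on $E_j$ and $d=-1$ elsewhere.

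Suppose first that $X$ and $X'$ share a point on the boundary of the disk of a singleton. There their angles differ by $e_\infty\pi$. Measure angles from the boundary tangent. This tangent turns by at most $2\pi$ between the ends of the two rays, both in the plane and in the round disk. Passing from the ends to the chords of the rays, and then to the bases, changes each angle by less than $2\pi$. Since $e_\infty>10$, we get $\varphi(X')>\varphi(X)$.

Otherwise, collapse the boundary arc at the apex of each triangle to a point and straighten the sides. By Lemma~\ref{lem:periodic}(1), the straightened carriers still meet. In an inscribed triangle, one ray has a greater angle than the base and the other has a smaller one. Let $V$ be the union of the base and the greater ray of $X$. Let $V'$ be the union of the base and the smaller ray of $X'$. For an arc, take the arc itself.

If $V$ and $V'$ were disjoint, all vertices of $X'$ would lie on one arc between vertices of $X$, and the carriers would be disjoint. So a side $Y\subset V$ crosses a side $Y'\subset V'$, and
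\[
\varphi(X')\ge\varphi(Y')>\varphi(Y)+d\pi\ge\varphi(X)+d\pi. \qedhere
\]
\end{proof}

\begin{lemma}\label{lem:solve}
For $J$ large there is a scanning $\theta$ that contains $\cL$, equals $\eta_0$ outside $S$, and whose copies satisfy
\[
\theta_{j+1}>\theta_j-\pi\ \text{ everywhere},\qquad
\theta_{j+1}>\theta_j\ \text{ on }E_j .
\]
\end{lemma}

\begin{proof}
Let $\alpha_j$ be the angle of the $j$th copy of $\cL$. Suppose that $z\in S$ lies on copies $i<j\le i+J$. Summing Lemma~\ref{lem:carrier} and using Lemma~\ref{lem:periodic}(2) gives
\begin{equation}\label{eq:chain}
\alpha_j(z)>\alpha_i(z)-\pi\,\#\{k: i\le k<j,\ z\notin E_k\}.
\end{equation}

Choose, equivariantly, continuous functions $c_j$ with $-\pi<c_j\le\kappa$ and $c_j>0$ on $E_j$. Let $F_j$ be the operation of adding $c_j$ to an angle, in the coordinate where the reflection between copies $j$ and $j+1$ is conjugation. It is increasing and commutes with adding $\pi$. We solve
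\begin{equation}\label{eq:sys}
\theta_{j+1}\ge F_j\theta_j .
\end{equation}
This system is invariant under $G$, and its solutions are closed under maxima and minima. For $\kappa$ small, $(\eta_j)$ is a solution.

Choose continuous $u_j$ with $|u_j-\eta_j|\le N\pi$, equal to $\alpha_j$ on copy $j$ of $\cL$, and at most $\eta_j$ outside $S$. We take them equivariant under the orientation preserving elements of $G$. Put
\[
\lambda_j=\max_{i\le j}F_{j-1}\cdots F_i\,u_i .
\]
By \eqref{eq:eta}, we can fix $J$ with $\eta_{i+J}>\eta_i+(2N+1)\pi$. For $\kappa$ small, the terms with $j-i\ge J$ are below $\eta_j-N\pi$ and can be omitted. Thus $(\lambda_j)$ is a continuous solution, and $\lambda_j\le\eta_j$ outside $S$.

Now let $u_i$ decrease to $\eta_i-N\pi$ off copy $i$ of $\cL$. Let $c_k$ decrease to $0$ on $E_k$ and to $-\pi$ elsewhere. By \eqref{eq:chain}, the limit of each term with $i<j$ is strictly less than $\alpha_j$ on copy $j$ of $\cL\cap S$. By compactness, this already holds at a finite stage. Then $\lambda_j=\alpha_j$ there.

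A reflection of $G$ transforms $(\lambda_j)$ into a solution $(\mu_j)$ that also equals $\alpha_j$ on the lines, with $\mu_j\ge\eta_j$ outside $S$. Let $\theta_j$ be the median of $\lambda_j$, $\eta_j$ and $\mu_j$. This is a solution, and it is equivariant under all of $G$. Smoothing $\theta_0$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:two}]
We show that the scanning of Lemma~\ref{lem:solve} is ahead. The proof for $\theta^\dagger$ is the same. Condition (A1) holds by construction. Condition (A2) holds on $\cL$, and outside $S$ we have $\Theta>0$. It remains to consider a point $z$ that lies on the same leaf as $\overline z$, inside a triangle $\Delta$. Let $Q$ be the component of $\Delta\cap\overline\Delta$ containing $z$.

If every corner of $Q$ is positive, then $Q\cap S\subset E_{-1}$, so $\Theta(z)>0$. Assume that some corner has degree $-1$. The triple crossings of Lemma~\ref{lem:periodic}(3) only add positive corners to components that meet $\R$, so we disregard them.

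\smallskip\noindent\emph{The shape of $Q$.} View $\Delta$ as a strip between $P$ and $f_a$. It is cut by chords of $\overline P\cup\overline{f_a}$. A chord from $P$ to $f_a$ has the same degree at both ends. Since there are no bigons, any other chord has both ends on $f_a$, and it encloses $a$ or ends at $a$. We call such a chord \emph{returning}. Its end degrees differ by one, and the returning chords are nested.

Hence $Q$ is a quadrilateral between two chords of the same kind, or the unique hexagon adjacent to the outermost returning chord, or the unique bigon inside the innermost one. The same description applies in $\overline\Delta$.

\smallskip\noindent\emph{The case $Q=\overline Q$.} The real axis crosses $Q$ between two opposite corners, and these are positive by (A2) for $\cL$. Along the upper half of $\partial Q$, the degree changes only across returning sides. There is at most one such side, unless $Q$ is a quadrilateral with four returning sides. In that case $f_a$ crosses $Q\cap\R$ in opposite directions at its two ends. The two real corners then have different degrees, so the degree of the upper corner lies between them. In every case all corners are positive, contrary to our assumption.

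\smallskip\noindent\emph{The case $Q\ne\overline Q$.} Both components are quadrilaterals. If one lies between two chords from $P$ to $f_a$, call it $Q$. Otherwise let $Q$ be the outer one. Let $\lambda$ be the side of $Q$ that separates it from $\overline Q$ in $\Delta$, and let $d$ be the smaller of its end degrees. One end of $\lambda$ is equal or adjacent to the corner of degree $-1$, so $d\in\{-1,0\}$. By Lemma~\ref{lem:solve},
\begin{equation}\label{eq:chord}
\Theta>d\pi\quad\text{along }\lambda .
\end{equation}

There is an end $w$ of $\lambda$, of degree $d$, such that $w$ and $\overline w$ are on the same line of $\cL$. Indeed, in the first situation one end lies on $P\cap\overline P$ or on $f_a\cap\overline{f_a}$. In the second, both ends lie on $f_a\cap\overline{f_a}$. By Corollary~\ref{cor:strong}, $A(w)=k_0\pi$ with $k_0\ge1$.

Consider graded arcs that join a point of $Q$ to its conjugate and cross $\lambda$ once. If such an arc lies in a leaf with $A=k\pi$, its crossing has degree $d_0+k$. By continuity, $d_0$ does not depend on the point. Letting the point tend to $w$ gives $d_0+k_0=d$.

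Now write $A(z)=k\pi$. Apply Lemma~\ref{lem:comp}(4) and \eqref{eq:chord} to the leaf joining $z$ and $\overline z$. We obtain $d_0+k\ge d$. Thus $k\ge k_0\ge1$, which proves (A2).
\end{proof}

\section{Moving the points}\label{sec:ind}

Two admissible positions are \textbf{connected} if they are joined by a finite sequence of admissible positions in which consecutive terms are comparable.

\begin{theorem}\label{thm:conn}
Any two admissible positions of an algebraic half braid are connected.
\end{theorem}

\begin{proof}
We use induction on $m=|Z|$. If $m=1$, there is only one position. Forgetting a $G$-orbit of points preserves admissibility and comparability.

Choose a cluster $K$ with $|K|\ge2$ and $e=e_K$ maximal. Its members have the form $y_K+ax^e$. Call the points of the orbit of $y_K$ the \emph{centers}.

\smallskip\noindent\emph{Adding the centers.} If the centers are not in $Z$, adjoining them gives another algebraic half braid. A small perturbation of the scanning in Theorem~\ref{thm:two} extends any admissible position to it. So we may assume that the centers are in $Z$.

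Let $O$ be the orbit of $y_K+ax^e$, where $a\ne0$ has minimal modulus in $K$. Put $Z_0=Z\setminus O$. We show that the theorem for $Z_0$ implies it for $Z$. Repeating this replaces $K$ and its conjugates by their centers, which leaves fewer than $m$ points.

\smallskip\noindent\emph{A standard copy of $O$.} Let $O^*$ be a copy of $O$ shrunk radially toward the centers. For this step, represent the half braid by an isotopy that rotates by $e\pi$ near the centers. Fix a generic angle $\alpha$ close to $(1+e)\pi/2$.

Given a position $u$ of $Z$ or of $Z_0$, choose a representative equal to $\alpha$ at the centers, and adjoin a sufficiently small $O^*$. Call the resulting position $u^*$. It is well defined, because the twist in Lemma~\ref{lem:twist} can be applied along a path of representatives. Formula \eqref{eq:twist} shows that $u\le u'$ implies $u^*\le u'^*$; to absorb the error, use a slightly smaller angle for $u$.

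If $u$ is admissible, so is $u^*$. Indeed, Lemma~\ref{lem:twist} applies to $u$ with the angle $\alpha>\pi/2$, and to $u^\dagger$ with the angle $\pi-(\alpha-e\pi)>\pi/2$.

\smallskip\noindent\emph{Moving $O$ to $O^*$.} Let $v$ be admissible for $Z$. The half braid $Z\cup O^*$ is algebraic. Apply Theorem~\ref{thm:two} to $v^*$ and obtain $\theta$.

Move the points of $O$ radially to the boundaries of their collars. Continue along the radial segments inside the pieces until they reach the collars of $O^*$. Since $G$ acts on the pieces by isometries, this second motion is a path of $G$-invariant sets $O_t$, disjoint from $Z_0$. By the last assertion of Theorem~\ref{thm:two}, the position of $\theta$ for $Z_0\cup O_t$ is $v$ at the start and $(v|_{Z_0})^*$ at the end.

Being ahead does not depend on the points. So every small generic perturbation of $\theta$ gives an admissible position of $Z_0\cup O_t$. Near any fixed $t$, these positions are comparable to the one given by a fixed slight increase of $\theta$. Therefore $v$ is connected to $(v|_{Z_0})^*$, where we identify $Z$ with $Z_0\cup O^*$ radially.

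If $v'$ is another admissible position, its restriction is connected to $v|_{Z_0}$ by hypothesis. Applying $*$ connects $v$ to $v'$.
\end{proof}

\section{Proof of Theorem A}\label{sec:proof}

Let $C_s$ be a fiber of a real morsification, with $s>0$ small, and let $D$ be its divide. Choose generic real coordinates. Then $C_s$ is a branched cover of degree $m$ of a disk $|x|\le r$, and we may draw $D$ over $[-r,r]$. For two morsifications we use the same coordinates.

We need three facts about links.
\begin{itemize}
\item For $D$ drawn in the unit disk, the link of $(C,0)$ is isotopic to
\[
L(D)=\{(p,u):p\in D,\ u\in T_pD,\ |p|^2+|u|^2=1\}.
\]
This is due to A'Campo \cite{AC99}; see \cite[\S7]{FPST} for arbitrary algebraic divides.
\item The bridge number of the knot of a branch is its multiplicity, by Schubert's results on torus knots and cables \cite{Sch}. Hence $L(D)$ has bridge number at least $m$.
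\item If a link is in thin position but not in bridge position, its exterior contains an essential planar surface with meridional boundary \cite{Th,Wu}.
\end{itemize}
Recall that the width of a presentation is the sum of its intersection numbers with one level sphere between each two consecutive critical values. Thin position minimizes the width. A presentation with $n$ maxima has width at most $2n^2$, with equality exactly when all minima lie below all maxima.

\begin{lemma}\label{lem:width}
Every presentation of the link of $(C,0)$ has width at least $2m^2$.
\end{lemma}

\begin{proof}
This is clear for the unknot and the Hopf link. In the other cases it suffices to exclude an essential surface $F$ with nonempty meridional boundary.

The Seifert pieces of the exterior correspond to the nodes of the minimal embedded resolution graph. We may assume that $F$ is horizontal or vertical in each piece \cite{Wa}. Every subgraph of the resolution graph is negative definite, so each connected subgraph defines a rational homology sphere.

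A meridian is not a fiber of the adjacent piece. This is clear if its arrow is attached to the node, and otherwise equality would give the chain joining them determinant zero. So $F$ is horizontal in some piece. Take a maximal connected union of horizontal pieces. Its boundary slopes on $F$ are meridians or fibers of the neighboring pieces. Filling along these slopes gives the manifold of a connected subgraph.

The pieces form a tree, so the part of $F$ in them can be oriented transversely to their fibers. It caps off to a closed surface with nonzero intersection number with a fiber. This is impossible in a rational homology sphere.
\end{proof}

\begin{proposition}\label{prop:bridge}
All ramification points of $x$ on the normalization of $C_s$ are real and simple. Some regular fiber over $(-r,r)$ consists of $m$ real points, and it separates the local minima of $x|_D$ from the local maxima.
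\end{proposition}

\begin{proof}
The Milnor fiber has Euler characteristic $\rebr+2\imbr-2\delta$, and $C_s$ has $\delta-\imbr$ nodes. Thus the normalization has Euler characteristic $\rebr$. By Riemann--Hurwitz, it has $m-\rebr$ ramification points, counted with multiplicity.

Let $k$ be the number of interior local extrema of $x$ on the curves of $D$. Then $k\le m-\rebr$. The height function $x$ on $L(D)$ has two extrema for each of these and one for each of the $2\rebr$ endpoints. So it has $k+\rebr\le m$ maxima. Lemma~\ref{lem:width} forces equality and bridge position. A level between the minima and the maxima meets $L(D)$ in $2m$ points, and hence meets $D$ in $m$ points.
\end{proof}

\begin{proof}[Proof of Theorem A]
For an admissible position $v$ of the half braid of $(C,0)$, glue $T(v)$ to $T(v^\dagger)$, drawing the latter from right to left. Call the resulting class of divides $D(v)$.

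If $v\le v'$ are admissible, they differ by a sequence of exchanges. By Theorem~\ref{thm:one}(2), passing from $v$ to $v'$ transfers the corresponding crossings from the right tangle to the left one. Thus $D(v)=D(v')$. By Theorem~\ref{thm:conn}, the class $D(v)$ does not depend on $v$.

Cut $C_s$ at the fiber given by Proposition~\ref{prop:bridge}. Each half, read toward the cut, is a real motion. All zeros of the discriminant are real. So the path along $[-r,r]$ that passes just above them is homotopic, in their complement, to the upper semicircle. Hence the positions of the two real motions are $v$ and $v^\dagger$ for a position $v$ of the half braid of $(C,0)$. By Theorem~\ref{thm:one}(1), $v$ is admissible and $D$ belongs to $D(v)$. This proves uniqueness.

It remains to exhibit a scannable divide in the class. In the spirit of the trace map of \cite{Po}, draw the $m$ graphs
\begin{equation}\label{eq:shadow}
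t\longmapsto\Re y_j\bigl(re^{i\pi(1-t)}\bigr),\qquad 0\le t\le1 .
\end{equation}
For $r$ small, each difference $y_i-y_j$ turns strictly clockwise, so the graphs are transverse. Perturb the motion slightly, keeping its ends invariant, so that there are no triple points and only conjugate points have equal real parts at the ends. Join each conjugate pair by a cap. The result is scannable.

Cut this divide at a generic $t$. Its halves are the tangles of two real motions in which the conjugate pairs first descend vertically. The resolved motion has the same real parts as the motion of the roots. Whenever two real parts agree, the imaginary parts are in the same order in both. So the two motions are linearly homotopic. Theorem~\ref{thm:one}(1) shows that the scannable divide also belongs to $D(v)$.
\end{proof}

\section{An example with three branches}\label{sec:ex}

Consider the germ
\[
(y^2+x^4)\bigl((y-x)^2-x^3\bigr)=0 .
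\]
It consists of a real cusp and a transverse pair of tangent conjugate branches. Here $m=4$, $\delta=2+1+4=7$ and $\imbr=1$. The roots are $\pm ix^2$ and $x\pm x^{3/2}$. On $x=re^{i\phi}$, with $\phi$ decreasing from $\pi$ to $0$, the graphs \eqref{eq:shadow} are
\[
\mp r^2\sin2\phi,\qquad r\cos\phi\pm r^{3/2}\cos(3\phi/2).
\]
Number the strands from the bottom, and write $\sigma_i$ for a crossing of strands $i$ and $i+1$. There are left caps on the pairs $(1,2)$ and $(3,4)$, then the six crossings
\[
\sigma_2\sigma_3\sigma_2\sigma_1\sigma_2\sigma_3,
\]
and a right cap on $(1,2)$. By Theorem~A, triangle moves transform the divide of every real morsification of this germ into this one.

\end{document}
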